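# Elliptic extension of reachable states and application to the heat equation in several dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe the reachable space of boundary controlled parabolic equations whose coefficients are measurable functions of one space variable. A state is reachable if and only if it is the trace of a finite energy solution of an explicit elliptic equation in one more variable, set on a triangle. This solution is unique, and its energy equals the least energy of a control acting in infinite time. Being an identity, the result passes to any dimension. It gives the exact reachable space of the heat equation on cylinders, annuli, geodesic balls and warped products, and in layered media. For a cylinder this space is the trace of a harmonic Bergman space. For an interval we recover the theorem of Hartmann and Orsoni, with equality of norms. As an application, we compute the optimal constant in the infinite-time observability inequality on warped products.

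## 1 Introduction

Consider a parabolic equation on a domain $\Omega$, initially at rest and driven by a square integrable boundary control. Which states can it take at a given time $\tau>0$? These states form the *reachable space*, and its description is one of the oldest problems in the control of the heat equation.

For an interval, Fattorini and Russell [FR71] gave a sufficient condition on the Fourier coefficients. The papers [MRR16, DE18, HKT20] showed, with increasing precision, that the answer involves holomorphic functions on the square $D$ having the interval as a diagonal. Orsoni [Or21] (see also [KNT22]) identified the reachable space with a sum of two Bergman spaces on sectors. Hartmann and Orsoni [HO21] then proved, by separation of singularities, that this sum is the Bergman space $A^2(D)$. Glass [Gl26] has since estimated the cost of reaching a function of $A^2(D)$ in small time. On the half-line, an isometric description goes back to Aikawa, Hayashi and Saitoh [AHS90].

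Much less is known beyond this model case. The results on variable coefficients in [HO22, ELT22, ET25] require holomorphic coefficients. In dimension $d\ge2$, Strohmaier and Waters [SW22] proved that reachable states extend holomorphically to $\{x+iy:|y|<\operatorname{dist}(x,\partial\Omega)\}$. They also proved that, for a ball, every function holomorphic near the closure of this set is reachable. Ervedoza and Tendani-Soler [ET25] added lower order terms in the ball. These multidimensional results are inclusions, and [ET25] singles out the role of the geometry of the domain and of the control set as an open problem.

This paper has two goals. The first is to replace holomorphic extension by an extension which makes sense for arbitrary coefficients and which computes the cost of control exactly. The second is to use this exactness, which allows summation over infinitely many transversal modes, to describe reachable spaces in any dimension.

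### 1.1 Results on one-dimensional equations

Let $\rho,a$ be positive measurable functions on $(0,L)$, and let $b,c,q$ be complex measurable functions. We assume that $\rho^{\pm1},a^{\pm1},b,c,q$ are bounded on $(\varepsilon,L)$ for every $\varepsilon>0$. The coefficients are called *regular* if these functions are bounded on $(0,L)$. On $X=L^2((0,L),\rho\,dx)$, with scalar product $\langle\cdot,\cdot\rangle$ and norm $\|\cdot\|$, consider
$$
Hv=\frac{-(av'+cv)'+bv'+qv}{\rho},\qquad H^*v=\frac{-(av'+\bar bv)'+\bar cv'+\bar qv}{\rho}.
$$
These operators are associated with the forms $\mathfrak a=\int_0^L\mathfrak e\,dx$ and $\mathfrak a^*=\int_0^L\mathfrak e^*dx$, where
$$
\mathfrak e(v,w)=av'\bar w'+bv'\bar w+cv\bar w'+qv\bar w,\qquad \mathfrak e^*(v,w)=\overline{\mathfrak e(w,v)}.
$$
We control the equation $\partial_tw+Hw=0$ at the point $L$, by
$$
w(t,L)=u(t)\quad\text{(Dirichlet case)}\qquad\text{or}\qquad(a\,\partial_xw+cw)(t,L)=u(t)\quad\text{(Neumann case)}.\tag{1.1}
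$$

The form domain $V$ consists of the functions $v\in H^1_{\rm loc}((0,L])$ such that
$$\|v\|_V^2=\int_0^L\big(a|v'|^2+(\rho+|q|)|v|^2\big)dx<\infty,$$
with $v(L)=0$ in the Dirichlet case. For regular coefficients we may also require $v(0)=0$. Otherwise the condition at $0$ is the natural one. Our standing assumption is that, for some $K>0$,
$$
|b|^2+|c|^2\le Ka(\rho+|q|),\qquad \operatorname{Re}\mathfrak a(v,v)\ge K^{-1}\|v\|_V^2\quad(v\in V).\tag{A}
$$
For regular coefficients, (A) holds after adding a large multiple $\kappa\rho$ to $q$. This multiplies solutions by $e^{-\kappa t}$ and does not change the states reachable in finite time.

Let $\mathcal G$ be the space of Lipschitz functions with compact support in $(0,L)$. States are regarded as antilinear functionals on $\mathcal G$, a function $f$ being identified with $g\mapsto\langle f,g\rangle$. Set
$$
\mathcal Cv=-(av'+\bar bv)(L)\quad\text{(Dirichlet case)},\qquad \mathcal Cv=v(L)\quad\text{(Neumann case)}.
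$$
Solutions are understood by transposition. Thus, for $u\in L^2(0,\infty)$, the control $t\mapsto u(-t)$, acting on $(-\infty,0)$, produces at time $0$ the state $\Phi u$ given by
$$
\langle\Phi u,g\rangle=\int_0^\infty u(t)\,\overline{\mathcal Ce^{-tH^*}g}\,dt,\qquad g\in\mathcal G.
$$
For $0<\tau\le\infty$, the reachable space in time $\tau$ is $\mathcal R_\tau=\Phi(L^2(0,\tau))$. For $f\in\mathcal R_\tau$ we write $N_\tau(f)$ for the least norm of a control $u\in L^2(0,\tau)$ with $\Phi u=f$.

We shall extend states to solutions of the elliptic equation
$$
H_xU+H_y^*U=0\qquad\text{in the triangle}\quad T=\{(x,y):0<x<y<L\}.\tag{1.2}
$$
Let $Q=(0,L)^2$, and let $\mathcal V$ be the space of functions $U$ on $Q$ whose horizontal and vertical sections belong to $V$ almost everywhere, with
$$
\|U\|_{\mathcal V}^2=\int_0^L\|U(\cdot,y)\|_V^2\,\rho(y)dy+\int_0^L\|U(x,\cdot)\|_V^2\,\rho(x)dx<\infty .
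$$
For $E\subset Q$, put
$$
Z_E(U,W)=\iint_E\Big[\rho(y)\,\mathfrak e\big(U(\cdot,y),W(\cdot,y)\big)(x)+\rho(x)\,\mathfrak e^*\big(U(x,\cdot),W(x,\cdot)\big)(y)\Big]dx\,dy .
$$
Let $\mathcal V_0$ consist of the elements of $\mathcal V$ which vanish outside $T$. We define
$$
\mathcal D=\{U|_T:\ U\in\mathcal V,\ Z_T(U,\varphi)=0\text{ for all }\varphi\in\mathcal V_0\},\qquad \|U\|_{\mathcal D}^2=2\operatorname{Re}Z_T(U,U).
$$
So $\mathcal D$ is the space of finite energy solutions of (1.2) which satisfy the homogeneous boundary conditions of $H$ on the side $x=0$ and of $H^*$ on the side $y=L$. Nothing is imposed on the hypotenuse. When $b=c=0$ and $q$ is real,
$$
\|U\|_{\mathcal D}^2=2\iint_T\Big[a(x)\rho(y)|U_x|^2+\rho(x)a(y)|U_y|^2+\big(q(x)\rho(y)+\rho(x)q(y)\big)|U|^2\Big]dx\,dy.
$$
Finally, let $\gamma U(x)=\mathcal C[U(x,\cdot)]$ be the remaining Cauchy datum on the side $y=L$. Its weak definition is given in (2.4). Here is the main result.

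**Theorem 1.1.** *Assume (A). Then $\mathcal D$ is a Hilbert space, $\gamma$ is injective on $\mathcal D$, and*
$$
\mathcal R_\infty=\gamma(\mathcal D),\qquad N_\infty(\gamma U)=\|U\|_{\mathcal D}\quad(U\in\mathcal D).
$$

To decide whether $f$ is reachable, one therefore solves a Cauchy problem for (1.2) from the upper side of $T$ and checks that the energy is finite.

The next theorem passes to finite time. We suppose that, for some $K>0$ and $m\ge1$,
$$
K^{-1}\le a,\rho\le K,\quad |b|+|c|\le K\sqrt m,\quad|q|\le Km,\quad\operatorname{Re}\mathfrak a(v,v)\ge K^{-1}\!\int_0^L(|v'|^2+m|v|^2)\ \ (v\in V).\tag{B}
$$
This implies (A). It holds with $m=1$ for all regular coefficients, after the same change of $q$ as above.

**Theorem 1.2.** *Assume (B). Then $\mathcal R_\tau=\gamma(\mathcal D)$ for every $\tau>0$. There is a constant $C$, depending only on $K$ and $L$, such that*
$$
\|U\|_{\mathcal D}\le N_\tau(\gamma U)\le e^{C/\tau}\|U\|_{\mathcal D},\qquad U\in\mathcal D,\quad 0<\tau\le1.
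$$

This contains null controllability with measurable coefficients, which for real equations is due to Alessandrini and Escauriaza [AE08]. It also gives the theorem of [HO21], in an isometric form.

**Corollary 1.3.** *For the heat equation on $(-L,L)$ with Dirichlet controls at both ends, $\mathcal R_\tau=A^2(D)$ for all $\tau$, where $D=\{x+is:|x|+|s|<L\}$. Moreover $N_\infty(f)^2=\int_D|f|^2\,dA$.*

The idea behind Theorem 1.1 is easiest to see for a real symmetric operator with Neumann control. If $p_t$ is the heat kernel, the reproducing kernel of $\mathcal R_\infty$ is $\int_0^\infty p_t(x,L)p_t(L,x')\,dt$. This is the Green function of $H_x+H_y$ on $Q$, taken between $(x,L)$ and the mirror image of $(x',L)$ in the diagonal. Up to a factor $2$, it is therefore the difference of the Neumann and Dirichlet Green functions of $T$. By the formula of Bergman and Schiffer [BS53], such a difference is the reproducing kernel of a space of finite energy solutions. Reflection in the diagonal is familiar from the work of Karlin and McGregor [KM59], and the positivity involved is reflection positivity in the sense of [GJ79]. We do not know of an earlier use of these ideas for reachable spaces.

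### 1.2 The reachable states in several dimensions

Let $\Omega=(0,L)\times M$, with variables $(x,z)$, and let the control belong to $L^2$ of time and of the end $\{L\}\times M$. We call the system *stratified* if expansion in some orthonormal basis $(e_j)$ of $L^2(M)$ splits it into systems (1.1), with operators $H_j$ satisfying (A). The constant in (A) may depend on $j$. We identify a state with the sequence of its components. We let $\mathcal D$ be the Hilbert sum of the spaces $\mathcal D_j$, with $\gamma$ acting componentwise. In the examples below, $\mathcal D$ is the space of finite energy solutions $U(x,y,z)$ of
$$
H_{x,z}U+H^*_{y,z}U=0\qquad\text{in }T\times M.
$$

**Theorem 1.4.** *For a stratified system, $\gamma$ is injective on $\mathcal D$, $\mathcal R_\infty=\gamma(\mathcal D)$ and $N_\infty(\gamma U)=\|U\|_{\mathcal D}$. In each of the following cases, $\mathcal R_\tau=\gamma(\mathcal D)$ for every $\tau>0$.*

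*(a) **Warped products.** The heat equation for the metric $dx^2+r(x)^2g_M$, with Dirichlet control at $x=L$ and zero Dirichlet data on the rest of the boundary. Here $M$ is a compact manifold of dimension $n\ge1$, possibly with boundary, and $r$ is smooth and positive on $[0,L]$.*

*(b) **Geodesic balls** in Euclidean space, in the sphere or in hyperbolic space, with Dirichlet control on the boundary.*

*(c) **Layered media.** The equation*
$$\rho(x)\partial_tw=\operatorname{div}(\mathbf A(x)\nabla w)-\beta(x)\cdot\nabla w-q_0(x)w\quad\text{on }(0,L)\times\mathbb T^{d-1},$$
*with Dirichlet or conormal conditions at the ends. Here $\rho^{\pm1},\mathbf A,\beta,q_0$ are bounded and measurable, $\rho>0$, $\mathbf A$ is real, symmetric and uniformly elliptic, and a large multiple of $\rho$ has been added to $q_0$.*

In cases (a) and (b) we scale $g_M$ so that $r(L)=1$. The theorem then says that $f$ is reachable if and only if $f(x,z)=-U_y(x,L,z)$, where $U$ vanishes for $y=L$, satisfies the boundary conditions on the uncontrolled boundary, and solves
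$$
U_{xx}+n\frac{r'(x)}{r(x)}U_x+U_{yy}+n\frac{r'(y)}{r(y)}U_y+\Big(\frac1{r(x)^2}+\frac1{r(y)^2}\Big)\Delta_MU=0
$$
in $T\times M$ with finite energy. This energy is
$$
N_\infty(f)^2=2\int_{T\times M}\Big(|U_x|^2+|U_y|^2+\big(r(x)^{-2}+r(y)^{-2}\big)|\nabla_MU|^2\Big)r(x)^nr(y)^n\,dx\,dy\,dz.\tag{1.3}
$$

For flat cylinders, and in particular for rectangles, the answer is again a Bergman space. Let $M\subset\mathbb R^{d-1}$ be a bounded domain, and let $\Delta_M$ be its Dirichlet Laplacian, with eigenbasis $(e_j)$ and eigenvalues $-\mu_j$. Denote by $b^2(D\times M)$ the space of functions $P=\sum P_j(x,s)e_j(z)$ in $L^2(D\times M)$ such that
$$
P_{xx}+P_{ss}+2\Delta_MP=0,
$$
in the sense that $\Delta P_j=2\mu_jP_j$ in $D$ for every $j$. After a dilation of $z$, these are square integrable harmonic functions vanishing on the lateral boundary.

**Theorem 1.5.** *Consider the heat equation on $(-L,L)\times M$, with Dirichlet controls on the two ends and zero lateral data. For every $\tau>0$,*
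$$
\mathcal R_\tau=\{P(\cdot,0,\cdot):P\in b^2(D\times M)\}.
$$
*Each reachable $f$ has exactly one such extension $P$ which is even in $s$, and $\|P\|_{L^2}^2\le N_\infty(f)^2\le33\|P\|_{L^2}^2$.*

Our last result shows that the criterion can be used in computations. It is known that the range of $e^{-\ell\sqrt{-\Delta}}$ is reachable when $\ell$ is large [FZ00]. On an interval the critical value is the length [FR71]. Ervedoza and Zuazua [EZ11] bounded it from above under the geometric control condition. For interior control, lower bounds are given in [LL21] by Agmon distances, and in [BHT26] by the largest distance to the control set. We find the exact value in case (a). For $0\le\nu\le\max r$, let $x_\nu=\min\{x:r(x)\ge\nu\}$, and put
$$
F(\nu)=\int_0^L\sqrt{\frac{\nu^2}{r(x)^2}+1}\;dx-\int_0^{x_\nu}\sqrt{\frac{\nu^2}{r(x)^2}-1}\;dx,\qquad \ell_*=\sup_\nu F(\nu).
$$

**Theorem 1.6.** *In case (a), the inclusion $e^{-\ell\sqrt{-\Delta}}L^2(\Omega)\subset\mathcal R_\tau$ holds if $\ell>\ell_*$ and fails if $0<\ell<\ell_*$. The same is true of the inequality*
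$$
\int_0^\infty e^{-\ell^2/(2t)}\|e^{t\Delta}g\|_{L^2(\Omega)}^2\,dt\le C\int_0^\infty\|\partial_xe^{t\Delta}g\|^2_{L^2(\{L\}\times M)}\,dt,\qquad g\in H^1_0(\Omega).
$$

Since $F(r(0))>L$, the threshold always exceeds the largest distance to the control set. For a flat cylinder it equals $\sqrt2\,L$.

Our method uses the splitting into modes in an essential way, and it leaves the following problem open.

**Question.** Does the reachable space admit a description by elliptic extension when the domain or the control region is not stratified?

Theorems 1.1 and 1.2 are proved in Section 2. Section 3 treats the remaining statements and some related control problems.

## 2 Proof of the one-dimensional theorems

By (A), the form $\mathfrak a$ is bounded and coercive on $V$. Hence $-H$ and $-H^*$ generate exponentially stable analytic semigroups. For some $\varepsilon>0$ we have (see [Ta79, §3.6])
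$$
\|e^{-tH}h\|_V\le Ct^{-1/2}e^{-\varepsilon t}\|h\|,\qquad \|e^{-tH}g\|_V+t^{1/2}\|He^{-tH}g\|\le Ce^{-\varepsilon t}\|g\|_V,
$$
and the same estimates hold for $H^*$.

If $v$ is in the domain of $H^*$, then $p=av'+\bar bv$ satisfies $p'=\bar cv'+\bar qv-\rho H^*v$. Also $\|v\|_V\le C\|H^*v\|$. The one-dimensional Sobolev inequality, applied to $v$ and $p$, gives $|v|^2+|v'|^2\le C\|v\|_V\|H^*v\|$ on $(L/2,L)$. Therefore, for $g\in\mathcal G$ and $v=e^{-tH^*}g$,
$$
\operatorname*{ess\,sup}_{(L/2,L)}\big(|v|^2+|v'|^2\big)\le C_g\,t^{-1/2}e^{-2\varepsilon t}.\tag{2.1}
$$
In particular $k_g(t)=\mathcal Ce^{-tH^*}g$ belongs to $L^2(0,\infty)$, so that $\Phi$ is well defined.

Write $\sigma U(x,y)=U(y,x)$. The definition of $\mathfrak e^*$ gives
$$
Z_{Q\setminus T}(\sigma U,\sigma W)=\overline{Z_T(W,U)},\qquad U,W\in\mathcal V.\tag{2.2}
$$
Elements of $\mathcal V$ are of class $H^1$ away from the axes, so they have a trace on the diagonal. This has two consequences.

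- If $W\in\mathcal V$, then $(W-\sigma W)\mathbf 1_T\in\mathcal V_0$.
- Let $U$ be a function on $T$ for which the integrals defining $\|U\|_{\mathcal V}$, taken over $T$, are finite. If $U$ satisfies the Dirichlet conditions imposed on the sides $x=0$ and $y=L$, then its even extension $\widetilde U=\sigma\widetilde U$ belongs to $\mathcal V$.

By (2.2) and (A),
$$2\operatorname{Re}Z_T(U,U)=Z_Q(\widetilde U,\widetilde U)\asymp\|\widetilde U\|_{\mathcal V}^2.$$
Thus $\mathcal D$ is a Hilbert space, with scalar product
$$
\langle U,W\rangle_{\mathcal D}=Z_T(U,W)+\overline{Z_T(W,U)}.
$$

The following lemma is the key step. We write $(\cdot,\cdot)$ for the scalar product of $L^2(Q,\rho(x)\rho(y)\,dx\,dy)$.

**Lemma 2.1.** *Let $0<\beta<L$. Let $g,h\in X$, where $g$ vanishes on $(\beta,L)$ and $h$ vanishes on $(0,\beta)$. Then the functional $\lambda_{g,h}(U)=(U,g\otimes h)$ on $\mathcal D$ satisfies*
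$$
\|\lambda_{g,h}\|_{\mathcal D'}^2=\int_0^\infty|\langle e^{-tH^*}g,h\rangle|^2\,dt.
$$

*Proof.* Put $v(t)=e^{-tH^*}g$, $w(t)=e^{-tH}h$ and
$$
W=\int_0^\infty v(t)\otimes w(t)\,dt.
$$
The integral converges in $\mathcal V$, since the integrand has norm $O(t^{-1/2}e^{-2\varepsilon t})$. For $U\in\mathcal V$ and $t>0$,
$$
Z_Q(U,v\otimes w)=(U,H^*v\otimes w+v\otimes Hw)=-\frac d{dt}(U,v\otimes w).
$$
Integration in $t$ gives
$$
Z_Q(U,W)=(U,g\otimes h),\qquad U\in\mathcal V.\tag{2.3}
$$
Note that $g\otimes h$ vanishes outside $T$.

We claim that $\sigma W|_T\in\mathcal D$. Indeed, if $\varphi\in\mathcal V_0$, then $\sigma\varphi$ vanishes on $T$. So (2.2) and (2.3) give
$$
\overline{Z_T(\sigma W,\varphi)}=Z_{Q\setminus T}(\sigma\varphi,W)=Z_Q(\sigma\varphi,W)=(\sigma\varphi,g\otimes h)=0.
$$

Now let $U\in\mathcal D$. Applying (2.3) to $\widetilde U$ and using (2.2), we obtain
$$
\lambda_{g,h}(U)=Z_T(U,W)+\overline{Z_T(\sigma W,U)}.
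$$
Since $U$ is a solution and $(W-\sigma W)\mathbf 1_T\in\mathcal V_0$, the first term equals $Z_T(U,\sigma W)$. Hence $\lambda_{g,h}(U)=\langle U,\sigma W\rangle_{\mathcal D}$. Consequently
$$
\|\lambda_{g,h}\|_{\mathcal D'}^2=\lambda_{g,h}(\sigma W)=\int_0^\infty\langle e^{-tH}h,g\rangle\langle e^{-tH^*}g,h\rangle\,dt.
$$
The two factors under the integral are complex conjugates of each other. ∎

We can now define the trace. Let $U\in\mathcal D$, and let $g\in\mathcal G$ be supported in $(0,\beta)$. For $\beta<y<L$ put
$$U_g(y)=\int_0^\beta U(x,y)\overline{g(x)}\rho(x)\,dx.$$
Test the equation with $g\otimes\theta$, where $\theta\in V$ vanishes on $(0,\beta)$. We find that
$$
H^*U_g(y)=-\mathfrak a(U(\cdot,y),g)\qquad\text{in }L^2(\beta,L),
$$
and that $U_g$ satisfies the homogeneous boundary condition of $H^*$ at $L$. In particular $U_g$ and $aU_g'+\bar bU_g$ are continuous up to $L$. We set
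$$
\langle\gamma U,g\rangle=\mathcal CU_g.\tag{2.4}
$$

The injectivity of $\gamma$ is a unique continuation property for an equation with measurable coefficients. We derive it from a growth estimate and the Phragmén–Lindelöf principle, in the spirit of [Be01].

**Lemma 2.2.** *Let $0<y_0<L$. Let $\theta_\zeta$ solve $H\theta=\zeta\theta$ on $(y_0,L)$, with $\theta(y_0)=0$ and $(a\theta'+c\theta)(y_0)=1$. Then $\theta_\zeta$ is entire in $\zeta$, and there is a constant $C$ such that, for every $\eta>0$,*
$$
\sup_{(y_0,L)}|\theta_\zeta|\le C_\eta\exp\big(\eta|\zeta|^{1/2}+C|\operatorname{Im}\sqrt\zeta|\big).
$$

*Proof.* The dependence on $\zeta$ is entire by Picard iteration. Write $\zeta=k^2$ with $|k|\ge1$, and put $Y=(k\theta,\ a\theta'+c\theta)$. Then
$$Y_1'=ka^{-1}Y_2+O(|Y|),\qquad Y_2'=-k\rho Y_1+O(|Y|).$$
Let $\rho_1,\alpha_1$ be smooth approximations of $\rho,a^{-1}$ in $L^1(y_0,L)$, with the same upper and lower bounds. The function $E=\rho_1|Y_1|^2+\alpha_1|Y_2|^2$ satisfies
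$$
|E'|\le C\big(|\operatorname{Im}k|+|k|\,|\rho_1a^{-1}-\rho\alpha_1|\big)E+C_1E,
$$
where only $C_1$ depends on the approximations. The $L^1$ norm of $\rho_1a^{-1}-\rho\alpha_1$ can be made arbitrarily small, and Gronwall's lemma concludes. ∎

**Lemma 2.3.** *If $U\in\mathcal D$ and $\gamma U=0$, then $U=0$.*

*Proof.* Fix $0<\alpha<\beta<y_0<L$. It suffices to prove that $f=U(\cdot,y_0)$ vanishes on $(\alpha,\beta)$. Put
$$
w_\lambda(x)=\int_{y_0}^LU(x,y)\,\overline{\theta_{\bar\lambda}(y)}\,\rho(y)\,dy.
$$
This is an entire function of $\lambda$, of order at most $1/2$, with values in $H^1(\alpha,\beta)$.

Let $g\in\mathcal G$ be supported in $(\alpha,\beta)$. Both Cauchy data of $U_g$ vanish at $L$: one by the boundary condition, the other because $\gamma U=0$. Green's formula on $(y_0,L)$ gives
$$
\int_{y_0}^L(H^*U_g)\,\overline{\theta_{\bar\lambda}}\,\rho\,dy=\lambda\int_{y_0}^LU_g\,\overline{\theta_{\bar\lambda}}\,\rho\,dy-U_g(y_0).
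$$
In other words,
$$
\mathfrak a(w_\lambda,g)+\lambda\langle w_\lambda,g\rangle=\langle f,g\rangle.\tag{2.5}
$$
By density this holds for all $g\in H^1_0(\alpha,\beta)$.

Let $J\Subset(\alpha,\beta)$ be an interval. Choose $\chi\in C_c^\infty(\alpha,\beta)$ with $0\le\chi\le1$, equal to $1$ within some distance $d_0>0$ of $J$. Let $\lambda=Re^{\pm i\vartheta}$ with $0<\vartheta\le\pi/3$, and put
$$\omega=\chi\,e^{-\delta\sqrt R\operatorname{dist}(\cdot,J)}.$$
Take $g=\omega^2w_\lambda$ in (2.5). Since $\operatorname{Re}\lambda\ge R/2$, the real part and Young's inequality give, for large $R$,
$$
R\|\omega w_\lambda\|^2\le C\|\omega'w_\lambda\|^2+CR^{-1}\|\omega f\|^2,
$$
with $C$ independent of $\vartheta$ and $\delta$. Moreover $|\omega'|\le\delta\sqrt R\,\omega+Ce^{-\delta d_0\sqrt R}$. We fix $\delta>0$ so small that the first of these two terms is absorbed, and obtain
$$
\|w_\lambda\|_{L^2(J)}\le CR^{-1}\|f\|_{L^2(\alpha,\beta)}+Ce^{-\delta d_0\sqrt R}\|w_\lambda\|_{L^2(\alpha,\beta)}.
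$$
By Lemma 2.2, the last norm is $O(e^{(\eta+C\vartheta)\sqrt R})$. Choose $\eta$ and $\vartheta$ with $\eta+C\vartheta<\delta d_0$. Then $w_\lambda|_J$ tends to $0$ along the two rays $\arg\lambda=\pm\vartheta$.

These rays divide the plane into two sectors of opening less than $2\pi$. As the order is at most $1/2$, the Phragmén–Lindelöf and Liouville theorems show that $w_\lambda|_J=0$ for all $\lambda$. By (2.5), $f=0$ on $J$. ∎

*Proof of Theorem 1.1.* Let $h_n$ be the multiple of the indicator function of $I_n=(L-1/n,L)$ normalized by
$$
\int_{I_n}h_n\rho\,dy=1\quad\text{(Neumann case)},\qquad\int_{I_n}h_n(y)\Big(\int_y^L\frac{ds}{a(s)}\Big)\rho(y)\,dy=1\quad\text{(Dirichlet case)}.
$$
Suppose that $v$ and $av'+\bar bv$ are continuous up to $L$, with $v(L)=0$ in the Dirichlet case. Then $\langle v,h_n\rangle\to\mathcal Cv$, and $|\langle v,h_n\rangle|\le C\operatorname{ess\,sup}_{I_n}(|v|+|v'|)$.

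Let $g\in\mathcal G$. By (2.1) and dominated convergence, $\langle e^{-tH^*}g,h_n\rangle\to k_g$ in $L^2(0,\infty)$. Lemma 2.1, applied to $h_n-h_{n'}$, shows that $(\lambda_{g,h_n})$ is a Cauchy sequence in $\mathcal D'$. Its limit is $U\mapsto\langle\gamma U,g\rangle$, because $\lambda_{g,h_n}(U)=\langle U_g,h_n\rangle$. Hence there is $G_g\in\mathcal D$, depending linearly on $g$, such that
$$
\langle\gamma U,g\rangle=\langle U,G_g\rangle_{\mathcal D}\quad(U\in\mathcal D),\qquad\|G_g\|_{\mathcal D}=\|k_g\|_{L^2(0,\infty)}.
$$
By Lemma 2.3, the $G_g$ are dense in $\mathcal D$. So $G_g\mapsto k_g$ extends to an isometry $S$ of $\mathcal D$ onto the closure of $\{k_g\}$, which is $(\ker\Phi)^\perp$. Finally,
$$\langle\Phi SU,g\rangle=\langle SU,k_g\rangle_{L^2}=\langle U,G_g\rangle_{\mathcal D}=\langle\gamma U,g\rangle.$$
Thus $\gamma=\Phi S$, the ranges of $\gamma$ and $\Phi$ coincide, and $SU$ is the control of least norm leading to $\gamma U$. ∎

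In the rest of this section we assume (B), and **all constants depend only on $K$ and $L$**. Write $\|v\|_m^2=\int_0^L(|v'|^2+m|v|^2)\,dx$. The numerical ranges of $H$ and $H^*$ lie in a set
$$\{\zeta:\operatorname{Re}\zeta\ge2c_0m,\ |\zeta|\le C\operatorname{Re}\zeta\}.$$
In particular $\|H^*e^{-tH^*}\|\le C/t$. Coercivity gives $\sqrt m\,\|v\|_m\le C\|H^*v\|$. The formula for $p'$ at the beginning of the section then yields $|\mathcal Cv|\le C\|H^*v\|$. Thus
$$
|\mathcal Ce^{-tH^*}g|\le Ct^{-1}\|g\|,\qquad g\in X.\tag{2.6}
$$

**Lemma 2.4.** *Let $f\in X$, $0<t\le1$ and $\kappa\ge0$. There is a control $u$ with $\Phi u=e^{-tH}f$ and*
$$
\Big(\int_0^\infty e^{2\kappa s}|u(s)|^2ds\Big)^{1/2}\le e^{C/t+C\sqrt\kappa}\,\|f\|.
$$

*Proof.* The input map of $H+\kappa$ is $u\mapsto\Phi(e^{-\kappa\,\cdot}u)$. By Theorem 1.1, it suffices to construct an extension of $e^{-tH}f$, with the required norm, in the space $\mathcal D^\kappa$ attached to $H+\kappa$.

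Let $\Gamma$ be the contour $\{c_0m+Re^{\pm i\vartheta}:R\ge0\}$, where $\vartheta<\pi/2$ is close enough to $\pi/2$. On $\Gamma$, both $\operatorname{Re}\lambda$ and the distance from $\lambda$ to the numerical range are at least $|\lambda|/C$. So $r_\lambda=(\lambda-H)^{-1}f$ satisfies $\|r_\lambda\|_m\le C\|f\|$.

Let $\psi_\lambda$ solve $(H^*+2\kappa+\lambda)\psi=0$ on $(0,L)$, with the homogeneous boundary condition at $L$ and $\mathcal C\psi=1$. It is entire in $\lambda$. Put $\omega=(|\lambda|+\kappa+m)^{1/2}$. Gronwall's lemma for the vector $(\omega\psi,\ a\psi'+\bar b\psi)$ gives $|\psi_\lambda|+|\psi_\lambda'|\le Ce^{C\omega}$. On $\Gamma$ we have $m\le C|\lambda|$. We define
$$
U=\frac1{2\pi i}\int_\Gamma e^{-t\lambda}\,r_\lambda\otimes\psi_\lambda\,d\lambda\quad\text{on }T.
$$
The energy norm of $U$ for $H+\kappa$ is at most
$$C\|f\|\int_\Gamma e^{-t|\lambda|/C+C\sqrt{|\lambda|}+C\sqrt\kappa}\,|d\lambda|\le e^{C/t+C\sqrt\kappa}\|f\|.$$

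Let $\varphi\in\mathcal V_0$. Its vertical sections vanish near $0$, so no condition on $\psi_\lambda$ at $0$ is needed to obtain
$$
Z_T(r_\lambda\otimes\psi_\lambda,\varphi)+2\kappa\,(r_\lambda\otimes\psi_\lambda,\varphi)=\big((H-\lambda)r_\lambda\otimes\psi_\lambda,\varphi\big)=-(f\otimes\psi_\lambda,\varphi).
$$
Since $\int_\Gamma e^{-t\lambda}\psi_\lambda\,d\lambda=0$ by Cauchy's theorem, we have $U\in\mathcal D^\kappa$. Finally $\mathcal C\psi_\lambda=1$, so $\gamma U$ is the Dunford integral for $e^{-tH}f$. ∎

*Proof of Theorem 1.2.* We use an iteration which opposes dissipation to cost, as in [LR95]. Let $0<\tau\le1$, and write $u^\sharp=u\mathbf 1_{(\tau,\infty)}$ for the tail of a control $u$. By (2.6), the formula
$$
\langle f,g\rangle=\int_\tau^\infty u(t)\,\overline{\mathcal Ce^{-(t-\tau/2)H^*}g}\,dt
$$
defines $f\in X$ with $\|f\|\le C\tau^{-1/2}\|u^\sharp\|_{L^2}$, and $\Phi u^\sharp=e^{-\tau H/2}f$. Lemma 2.4 provides a control $\tilde u$ such that
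$$
\Phi\tilde u=\Phi u^\sharp,\qquad\|\tilde u\|_{L^2}\le\Lambda\|u^\sharp\|_{L^2},\qquad\|\tilde u^\sharp\|_{L^2}\le\Lambda e^{-\kappa\tau}\|u^\sharp\|_{L^2},
$$
where $\Lambda=e^{C/\tau+C\sqrt\kappa}$. Take $\kappa=(C_1/\tau)^2$, with $C_1$ so large that $\Lambda e^{-\kappa\tau}\le1/2$.

Put $u_0=u$ and $u_{n+1}=\tilde u_n$. The control $\sum_{n\ge0}u_n\mathbf 1_{(0,\tau)}$ has norm at most $(1+2\Lambda)\|u\|_{L^2}$. Its image under $\Phi$ is the telescoping sum $\sum(\Phi u_n-\Phi u_{n+1})=\Phi u$. Hence $\mathcal R_\tau=\mathcal R_\infty$ and $N_\infty\le N_\tau\le e^{C/\tau}N_\infty$. For $\tau>1$ we have $\mathcal R_1\subset\mathcal R_\tau\subset\mathcal R_\infty$. Theorem 1.1 completes the proof. ∎

## 3 Reachable states of the heat equation in several dimensions

### 3.1 Stratified systems and cylinders

*Proof of Theorem 1.4.* A state $(f_j)$ belongs to $\mathcal R_\tau$ if and only if $\sum_jN_\tau(f_j)^2<\infty$, and this sum is $N_\tau(f)^2$. The assertions on $\mathcal R_\infty$ therefore follow from Theorem 1.1. By Theorem 1.2, $\mathcal R_\tau=\mathcal R_\infty$ as soon as the $H_j$ satisfy (B) with a common $K$.

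In case (a), take for $(e_j)$ an eigenbasis of $-\Delta_M$, with eigenvalues $\mu_j$. Then $\rho=a=r^n$, $b=c=0$ and $q=\mu_jr^{n-2}$. By Poincaré's inequality, (B) holds with $m=1+\mu_j$ and a common $K$. Formula (1.3) is Parseval's identity.

In case (c), the mode $e^{i\xi\cdot z}$ has coefficients
$$
a=\mathbf A_{xx},\qquad b=\beta_x-i\mathbf A_{xz}\cdot\xi,\qquad c=i\mathbf A_{xz}\cdot\xi,\qquad q=\mathbf A_{zz}\xi\cdot\xi+i\beta_z\cdot\xi+q_0.
$$
By Gårding's inequality, (B) holds with $m=1+|\xi|^2$ and a common $K$.

In case (b), polar coordinates give the same coefficients as in (a), with $M$ a sphere and $r$ vanishing at $0$. The centre has zero capacity, so the spaces $V$, with no condition at $0$, are the components of $H^1_0(\Omega)$. Assumption (A) follows from Poincaré's inequality. Every element of $\mathcal R_\infty$ has the form $f_1+e^{\tau\Delta/2}f_2$, with $f_1\in\mathcal R_\tau$ and $f_2\in L^2(\Omega)$. The heat equation on a smooth compact manifold is null controllable from its boundary in any time [LR95]. Hence $e^{\tau\Delta/2}f_2\in\mathcal R_{\tau/2}$, and $\mathcal R_\infty=\mathcal R_\tau$. ∎

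*Proof of Theorem 1.5 and Corollary 1.3.* Consider a single mode, that is, $H=-\partial_x^2+\mu$ on $(-L,L)$, with $\mu\ge0$ and controls $u_\pm$ at $\pm L$. The even and odd parts of the solution solve (1.1) on $(0,L)$, with a Neumann and a Dirichlet condition at $0$ respectively. Their controls are $(u_+\pm u_-)/2$. Hence
$$N_\tau(f)^2=2N_\tau(f_{\rm even})^2+2N_\tau(f_{\rm odd})^2.$$
Both systems satisfy (B) with $m=1+\mu$ and $K$ independent of $\mu$. So $N_\tau$ and $N_\infty$ are equivalent, uniformly in $\mu$.

The substitution $s=L-y$ maps $T$ onto the quarter $D\cap\{x>0,s>0\}$, and (1.2) becomes $\Delta U=2\mu U$. Reflect the two extensions oddly in $s$, and evenly or oddly in $x$, and add them. Theorem 1.1 then says that $f$ is reachable if and only if $f=U_s(\cdot,0)$, where $U\in H^1(D)$ is odd in $s$ and solves $\Delta U=2\mu U$. This $U$ is unique, and
$$
N_\infty(f)^2=\int_D\big(|U_x|^2+|U_s|^2+2\mu|U|^2\big).\tag{3.1}
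$$

If $\mu=0$, the harmonic functions which are odd in $s$ are
$$U=\frac{G(x+is)-G(x-is)}{2i},$$
with $G$ holomorphic in $D$. Then $f=G'$ on the diagonal, and $|\nabla U|^2=\frac12\big(|G'(x+is)|^2+|G'(x-is)|^2\big)$. This proves Corollary 1.3.

In general, $P=U_s$ is an even solution of $\Delta P=2\mu P$ which extends $f$, and $\|P\|_{L^2(D)}\le N_\infty(f)$. Conversely, let $P\in L^2(D)$ be a solution which is even in $s$. Then $U(x,s)=\int_0^sP(x,s')\,ds'$ is an odd solution. Put $\delta=L-|x|-|s|$, so that $|\nabla\delta|^2=2$. Testing the equation for $P$ with $(\delta-\eta)_+^2P$ and letting $\eta\to0$ gives
$$
\int_D\delta^2\big(|\nabla P|^2+2\mu|P|^2\big)\le8\int_D|P|^2.
$$
On each vertical segment we apply Hardy's inequality
$$\int_0^h\Big|\int_0^sg\Big|^2ds\le4\int_0^h(h-s)^2|g(s)|^2ds$$
to $P_x$ and to $P$. This shows that $U\in H^1(D)$ and that
$$\int_D\big(|U_x|^2+2\mu|U|^2\big)\le32\int_D|P|^2.$$
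By (3.1), $N_\infty(f)^2\le33\|P\|^2_{L^2(D)}$.

Now sum over $\mu=\mu_j$. Since every element of $b^2(D\times M)$ has the same trace on $s=0$ as its even part, Theorem 1.5 follows. ∎

### 3.2 The sharp threshold

We are in case (a), with $r(L)=1$. We need a rough form of the Liouville–Green estimates. Write $|v|_k=k|v|+|v'|$.

**Lemma 3.1.** *Let $p$ range over a compact set of real continuous functions on $[0,L]$, and let $v$ be a real solution of $(r^nv')'=k^2p\,r^nv$. Then, uniformly as $k\to\infty$,*
$$
|v|_k(x')\le|v|_k(x)\exp\Big(k\Big|\int_x^{x'}\!\sqrt{p_+}\Big|+o(k)\Big).
$$
*If $v(x)=0$ and $p\ge0$ between $x$ and $x'$, the reverse inequality also holds.*

*Proof.* Given $\eta>0$, choose a smooth $w$ with $|p|+\eta\le w\le|p|+2\eta$, whose $C^1$ norm is bounded in terms of $\eta$. The function $E=v'^2+k^2wv^2$ satisfies
$$
|E'|\le\Big(k\,\frac{p+w}{\sqrt w}+C_\eta\Big)E\le\big(2k\sqrt{p_+}+3k\sqrt\eta+C_\eta\big)E.
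$$
This gives the upper bound. For the lower bound we may assume that $x'>x$ and $v'(x)>0$. Then $v,v'\ge0$ on $[x,x']$, and $G=v'+k\sqrt w\,v$ satisfies
$$
G'\ge\Big(\frac{kp}{\sqrt w}-C_\eta\Big)G\ge\big(k\sqrt p-2k\sqrt\eta-C_\eta\big)G.\qquad∎
$$

*Proof of Theorem 1.6.* Let $\phi(x)e_j(z)$ be a normalized eigenfunction of $-\Delta$, with $\phi$ real and eigenvalue $k^2$. Put $\nu=\sqrt{\mu_j}/k$, so that $\nu\le\max r$. The extension of this eigenfunction is $U=\phi(x)\psi(y)e_j(z)$, where
$$(H_j+k^2)\psi=0,\qquad\psi(L)=0,\qquad\psi'(L)=-1.$$
Lemma 3.1 applies to $\phi$ with $p=\nu^2/r^2-1$, and to $\psi$ with $p=\nu^2/r^2+1$. Set
$$
A_\nu(x)=\int_0^x\sqrt{(\nu^2/r^2-1)_+},\qquad B_\nu(y)=\int_y^L\sqrt{\nu^2/r^2+1}.
$$
Then $F(\nu)=B_\nu(0)-A_\nu(x_\nu)$, and $|\psi|_k(y)=e^{kB_\nu(y)+o(k)}$.

*Upper bound.* The Sobolev inequality gives $|\phi|_k\le Ck^{3/2}$ on $[0,L]$. Since $\phi(0)=0$, both parts of Lemma 3.1 apply on $[0,x_\nu]$. Hence
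$$
|\phi|_k(x)\le\exp\big(kA_\nu(\min(x,x_\nu))-kA_\nu(x_\nu)+o(k)\big).
$$
The functions $B_\nu(x)$ and $B_\nu(x)+A_\nu(\min(x,x_\nu))$ are decreasing. So $|\phi|_k(x)\,|\psi|_k(y)\le e^{kF(\nu)+o(k)}$ on $T$, and (1.3) yields
$$N_\infty(\phi e_j)\le e^{\ell_*k+o(k)}.$$
If $\ell>\ell_*$ and $g\in L^2(\Omega)$, Weyl's law shows that the eigenfunction expansion of $e^{-\ell\sqrt{-\Delta}}g$ converges absolutely in $\mathcal R_\infty$.

*Lower bound.* Fix $\nu_0\in(0,\max r]$ and a small $\delta>0$, and put $x_0=x_{\nu_0}$. Choose a nonzero $\chi\in C_c^\infty(0,L)$ supported in $(x_0-\delta,x_0+\delta)$. For large $j$, let
$$
k_0=\frac{\sqrt{\mu_j}}{\nu_0},\qquad g(x)=\chi(x)\exp\Big(ik_0x\sqrt{1-\nu_0^2/r(x_0)^2}\Big).
$$
Then $\|(H_j-k_0^2)g\|\le C\delta k_0^2\|g\|$. So at least three quarters of $\|g\|^2$ is carried by the eigenfunctions of $H_j$ with $|k^2-k_0^2|\le2C\delta k_0^2$. There are $O(k_0)$ of these, by comparison with the operator for $\mu_j=0$. One of them, $\phi$, therefore satisfies $|\phi(x_1)|\ge e^{-o(k)}$ at some point $x_1$ with $|x_1-x_0|<\delta$. For this eigenfunction $\nu=\nu_0+O(\delta)$. By Lemma 3.1,
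$$
|\phi|_k(x)\ge\exp\big(-kA_\nu(x_1)-C\delta k-o(k)\big),\qquad0<x<\delta.
$$
The function $\psi$ is nonnegative and decreasing, so $\int_{2\delta}^{3\delta}|\psi|_k\le(k\delta+1)\psi(2\delta)$. Hence
$$
\psi(y)\ge\exp\big(kB_\nu(3\delta)-o(k)\big),\qquad\delta<y<2\delta.
$$
We restrict the integral (1.3) to $(0,\delta)\times(\delta,2\delta)\times M$ and use $\mu_j\asymp k^2$. As $A$ and $B$ are jointly continuous, we obtain
$$
N_\infty(\phi e_j)\ge\exp\big(k(F(\nu_0)-\epsilon(\delta))-o(k)\big),
$$
where $\epsilon(\delta)\to0$ as $\delta\to0$.

If $e^{-\ell\sqrt{-\Delta}}$ maps $L^2(\Omega)$ into $\mathcal R_\infty$, it is bounded by the closed graph theorem. Thus $N_\infty(\phi e_j)\le Ce^{\ell k}$. Letting $j\to\infty$ and then $\delta\to0$, we get $\ell\ge F(\nu_0)$. Since $F(0)\le F(r(0))$, it follows that $\ell\ge\ell_*$.

Finally, by duality the inclusion is equivalent to
$$\|e^{-\ell\sqrt{-\Delta}}g\|_{L^2(\Omega)}^2\le C\int_0^\infty\|\partial_xe^{t\Delta}g\|^2_{L^2(\{L\}\times M)}\,dt.$$
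Laplace's method gives $\int_0^\infty e^{-\ell^2/(2t)-2k^2t}\,dt=e^{-2\ell k+o(k)}$. So the integral inequality has the same threshold. ∎

### 3.3 Remarks on related control problems

**The optimal control.** Assume that the coefficients are regular, and let $\operatorname{Re}\lambda>0$. Let $\phi_\lambda$ solve $(H+\lambda)\phi=0$, with the homogeneous condition at $0$ and datum $1$ in (1.1). Let $\psi_\lambda$ solve $(H^*-\lambda)\psi=0$, with the homogeneous condition at $L$ and $\mathcal C\psi=1$. Then $\phi_\lambda\otimes\psi_\lambda\in\mathcal D$, its trace is $\phi_\lambda$, and Green's formula gives $\Phi(e^{-\lambda\,\cdot})=\phi_\lambda$. The control $u=SU$ of least norm leading to $\gamma U$ is orthogonal to $\ker\Phi$. It is therefore given by
$$
\int_0^\infty u(t)e^{-\bar\lambda t}\,dt=\langle U,\phi_\lambda\otimes\psi_\lambda\rangle_{\mathcal D}.
$$

**Controls on several faces.** Reachable spaces add when controls are added. For a rectangular box in $\mathbb R^d$ controlled on its whole boundary, the reachable space is thus the sum of $d$ spaces given by Theorem 1.5. For an interval controlled at both ends, with regular coefficients having no symmetry, it is the sum of two spaces given by Theorem 1.2. We do not have a description of these sums by a single extension.

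**Degenerate equations.** The first part of Theorem 1.4 requires no uniformity in $j$. It therefore applies on $(0,L)\times\mathbb T$, with Dirichlet control, to the Grushin equation $w_t=w_{xx}+x^2w_{zz}$ and to the Kolmogorov equation $w_t+xw_z=w_{xx}$. Their spaces $\mathcal R_\infty$ consist of the traces of the finite energy solutions of
$$
U_{xx}+U_{yy}+(x^2+y^2)U_{zz}=0\qquad\text{and}\qquad U_{xx}+U_{yy}=(x-y)U_z,
$$
respectively. Theorem 1.2 does not apply uniformly to these equations, and we make no claim about finite time.
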